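\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern,enumitem,xcolor}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sH}{\mathsf H}
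\newcommand{\sN}{\mathsf N}
\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\bk}{\mathbf k}
\newcommand{\tA}{\widetilde A}
\newcommand{\tH}{\widetilde H}
\newcommand{\hH}{\widehat H}
\newcommand{\rH}{\mathrm H}
\newcommand{\rQ}{\mathrm Q}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Av}{Av}

\title[Blow-ups and equisingularity for Hilbert schemes]
{Blow-ups and equisingularity for Hilbert and Quot schemes\\
of plane curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C=\sum n_iC_i$ be a plane curve germ over $\F_q$ with local ring
$A$, and put $\tA=\bigoplus O_i^{n_i}$, where $O_i$ is the
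normalization of the branch $C_i$. We prove that one series in
$\Z[u][[t]]$ counts by colength both the submodules of $\tA$, at
$u=q$, and the ideals of $A$, at $u=qt$. The series depends only on
the equisingularity class of $C$ and on the Frobenius action on its
branches. The characteristic is arbitrary, and $C$ may be reducible
and nonreduced. Thus the punctual Hilbert schemes of all plane curve
singularities have polynomial point counts. Over $\C$ we obtain the
Hilb-vs-Quot conjecture of Kivinen and Trinh, with its parabolic and
higher-rank forms.

The proof shows that on both sides a blow-up acts by the nabla
operator and the addition of a smooth branch acts by a vertex
operator. For ideals, the main step is a homogeneity theorem for
orbital integrals on pairs consisting of a matrix and a vector.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

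For a plane branch $A\subseteq O=\F_q[[s]]$, Oblomkov
\cite[Thm.~1.2]{Ob1} proved that the number of $A$-submodules
generating $O^n$ is a polynomial in $q$ determined by $n$ and the
multiplicity sequence. In \cite{Ob2} he refined this by colength.
We extend the refined count to all plane curve germs, and we show
that, after the substitution $q\mapsto qt$, it also counts the ideals
of the local ring (Theorem~\ref{thm:introA}). This proves conjectures
of Cherednik and of Kivinen and Trinh
(Theorem~\ref{thm:introB}). Both counts are computed by two operator
identities (Theorem~\ref{thm:introC}).

\subsection{Ideal counts and lattice counts}
Let $F=\F_q$ and $R=F[[x,y]]$. A \emph{germ} $C$ is given by a nonzero
$f\in R$, up to units. Write $f=\prod_if_i^{n_i}$ with distinct
irreducible factors, let $O_i$ be the normalization of $R/(f_i)$, and
put
\[
 A_C=R/(f),\qquad \tA_C=\bigoplus_iO_i^{\,n_i}.
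\]
Summing over $R$-submodules of finite colength, we define
\[
 \zeta^\rH_C=\sum_{L\subseteq A_C}t^{\dim_FA_C/L},\qquad
 \zeta^\rQ_C=\sum_{L\subseteq\tA_C}t^{\dim_F\tA_C/L}.
\]
The first series counts the points of the punctual Hilbert schemes of
$C$, and the second those of the Quot schemes of $\tA_C$. Let $E_C$ be
the finite set of $R$-submodules which generate $\tA_C$ over
$\prod_iO_i$.

An \emph{axis} for $C$ is a smooth germ $\ell$, say $\ell=\{x=0\}$,
which is not a component of $C$. It is \emph{transverse} if the
intersection number $C\cdot\ell$ equals $\mult(C)$. For a
finite-dimensional $F[y]$-module $N$, consider the symmetric function
\[
 \sH_N=\sum_{0=N_0\subseteq N_1\subseteq\cdots}\
       \prod_{i\ge1}X_i^{\dim_FN_i/N_{i-1}},
\]
where the chains of submodules exhaust $N$. The \emph{flag series}
\[
 \cF^\rH_{C,\ell}=\sum_{L\subseteq A_C}t^{\dim A_C/L}\,\sH_{L/xL},
 \qquad
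 \cF^\rQ_{C,\ell}=\sum_{L\subseteq\tA_C}t^{\dim\tA_C/L}\,\sH_{L/xL}
\]
have degree $C\cdot\ell$ in $X$. Their coefficients count the points
of the parabolic Hilbert and Quot schemes, and at $X=(1,0,0,\dots)$
they become $\zeta^\rH_C$ and $\zeta^\rQ_C$.

The \emph{type} of $C$ records its geometric branches, with their
coefficients $n_i$, their multiplicity sequences, their pairwise
intersection numbers, and their permutation by Frobenius. The type is
\emph{split} if this permutation is trivial. The type of a pair
$(C,\ell)$ is the type of $C+\ell$ with $\ell$ marked. We consider
only types which occur over some finite field.

\subsection{Main results}

\begin{theorem}[Theorem~\ref{thm:main}, Corollary~\ref{cor:num}]
\label{thm:introA}
For every type there is a series $\mathbf Z(u,t)\in\Z[u][[t]]$ such
that
\[
 \zeta^\rQ_C=\mathbf Z(q,t),\qquad \zeta^\rH_C=\mathbf Z(qt,t)
\]
for every germ $C$ of this type over every finite field $\F_q$. The
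same holds for the flag series of a pair $(C,\ell)$, with a symmetric
function $\mathbf F(X;u,t)$ in place of $\mathbf Z$. For a split type
there is $\mathbf P\in\Z[u,t]$ with
\[
 \mathbf Z=\frac{\mathbf P(u,t)}{\prod_i\prod_{j=0}^{n_i-1}(1-u^jt)},
 \qquad \mathbf P(q,t)=\sum_{L\in E_C}t^{\dim\tA_C/L}.
\]
\end{theorem}
\noindent If $C$ is $n$ times a branch $\{f=0\}$, then
$\mathbf P(q,1)$ is the counting polynomial of \cite[Thm.~1.2]{Ob1}.
The theorem says that its refinement by colength determines the
number of ideals of every colength in $R/(f^n)$. For $n=1$ this is
Cherednik's conjecture \cite[Conj.~4.5]{Ch}, in the form explained in
\cite[\S2]{KTr}.

\begin{theorem}[Theorem~\ref{thm:complex}]\label{thm:introB}
Let $C$ be a plane curve germ over $\C$, not necessarily reduced, with
an axis $\ell$. In the two flag series, replace point counts by
Hodge--Deligne polynomials in the variables $a,b$. Then
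\[
 \cF^\rQ_{C,\ell}=\mathbf F(X;ab,t),\qquad
 \cF^\rH_{C,\ell}=\mathbf F(X;abt,t),
\]
where $\mathbf F$ belongs to the split type of $(C,\ell)$.
\end{theorem}
\noindent For reduced $C$ this proves the Hilb-vs-Quot conjecture and
its parabolic refinement \cite[Conjs.~1 and~2]{KTr}. For multiples of
a reduced germ it proves, at the level of Hodge--Deligne polynomials,
the higher-rank identity predicted in \cite[\S1.1, item~(b)]{HJO}.

In the next statement, $u=q$ for the series $\cF^\rQ$ and $u=qt$ for
the series $\cF^\rH$. On symmetric functions of degree $m$ we put
$\sN=u^{\binom m2}\omega\nabla\omega$, where $\nabla$ is the
Bergeron--Garsia operator with parameters $(u^{-1},t)$. Square
brackets denote plethystic substitution, $\Omega=\sum_{j\ge0}h_j$, and
$\psi_d$ raises each of $X_i$, $t$, $u$ to the power $d$.

\begin{theorem}[Proposition~\ref{prop:add}, Theorem~\ref{thm:blowup}]
\label{thm:introC}
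Let $\ell$ be an axis for $C$, and let $m=C\cdot\ell$. Both flag
series satisfy the following identities.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\ell'$ is a smooth germ with $m<k=\ell\cdot\ell'<\infty$,
then
\[
 \cF_{C+\ell,\ell'}=\frac1{1-t}\,[z^k]\ \Omega[zX]\
 \cF_{C,\ell}\bigl[uX+(1-t)(1-u)/z\bigr].
\]
\item Let $\ell$ be transverse, and let $E$ be the exceptional curve
of the blow-up of the origin. For a closed point $p\in E$, let $C_p$
be the strict transform at $p$, regarded as a germ over the residue
field of $p$. Then
\[
 \cF_{C,\ell}=\sN\prod_{p\in E}\psi_{\deg p}\bigl(\cF_{C_p,E}\bigr).
\]
\end{enumerate}
\end{theorem}

\subsection{Method and earlier work}
\paragraph{\textbf{From ideals to orbital integrals.}}
By duality, ideals correspond to lattices which are stable under a
matrix and contain a fixed cyclic vector. They are therefore counted
by orbital integrals on $\mathfrak{gl}_m\oplus K^m$, where $K=F((x))$;
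compare \cite{Yun,GK}. A blow-up divides the matrix by $x$. We prove
that this changes the flag series by a linear operator independent of
the curve. The argument adapts DeBacker's descent for invariant
distributions \cite{DeB} to the presence of a vector. The role of
$\mathfrak{sl}_2$-triples is played by the flags which Achar and
Henderson \cite{AH} attach to a nilpotent matrix and a vector; see
\cite{Jo} for the graded orbits.

\paragraph{\textbf{Changing the axis.}}
After a blow-up the axis may be tangent to the curve. We recover the
flag series for such an axis from the scalar series of $C+D$, where
$D$ is a union of smooth branches close to the axis. Computing the
series of $D+D'$ in two ways then identifies the blow-up operator. The
idea of an induction which alternates blow-ups with the addition of
components comes from Maulik's work on Euler characteristics
\cite{Ma}.

\paragraph{\textbf{Relation with the work of Oblomkov.}}
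The polynomiality theorem of \cite{Ob1} extends the tame rank-one
theorem of Kivinen and Tsai \cite{KTs}. For multiples of one split
branch, \cite{Ob2} proves the assertions of Theorem~\ref{thm:introA}
about $\tA_C$ in the Grothendieck ring of varieties, and expresses
$\mathbf P$ through elliptic Hall operators. That paper explicitly
leaves the Hilbert schemes aside. By Theorem~\ref{thm:introA}, its
formula \cite[Thm.~1.3]{Ob2} computes them as well, on setting $Q=qt$
and $T=t$. Our Proposition~\ref{prop:quot} is a counting version of
one step of the transfer in \cite{Ob2}, and it rests on the same two
ideas, unobstructed lifting and Krylov flags. We include a short proof
which allows any residual operator. For the appearance of $\nabla$ in
lattice counts of this kind, see also \cite{CM}.

\paragraph{\textbf{Relation with link homology.}}
Kivinen and Trinh verified their conjecture for $y^n=x^d$ with
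$n\le3$ prime to $d$, and for a few further curves
\cite[\S1.6]{KTr}. They also identified the Quot series of $y^n=x^d$
with Khovanov--Rozansky homology when $\gcd(n,d)=1$ or $n\mid d$
\cite[Thm.~5]{KTr}. By \cite[\S1.4]{KTr}, Theorem~\ref{thm:introB}
therefore gives the Oblomkov--Rasmussen--Shende conjecture
\cite[Conj.~2]{ORS} for these germs. The coprime case has also been
stated by Kivinen; see the account in \cite[\S1.1]{Su}. For general
germs that conjecture is false \cite{Su}. Theorem~\ref{thm:introB}
shows that its geometric side is nevertheless a topological invariant.

\paragraph{\textbf{What remains open.}}
We prove identities of point counts and of Hodge--Deligne polynomials,
not of classes in the Grothendieck ring. We do not determine the Quot
series of $A_C^{\,n}$ for $n\ge2$. That count involves $n$ vectors,
and our descent depends on the finiteness of the number of nilpotent
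orbits, which fails for two vectors. We also do not settle the
positivity Conjecture~P of \cite{Ob1}.

\subsection{External inputs and organization}
We use standard facts on Hall--Littlewood and Macdonald polynomials,
including Jing's formula \cite{Ji} and an identity of Garsia, Haiman
and Tesler \cite{GHT}. They are stated in Section~\ref{sec:sym}. We
also use Lang's theorem, the rationality of zeta functions \cite{Dw},
and, over $\C$, a theorem of Katz \cite{Ka}. The proofs do not depend
on \cite{Ob1,Ob2}.

Section~\ref{sec:add} treats the addition of smooth branches.
Section~\ref{sec:nil} contains the statements over the residue field
which are needed for the blow-up formula of Section~\ref{sec:blowup}.
Section~\ref{sec:main} proves Theorems~\ref{thm:introA}
and~\ref{thm:introB}, and Section~\ref{sec:ex} gives examples.

\subsection{Conventions}
We put $\fo=F[[x]]$, $K=F((x))$, $\Bbbk=\C((t))$ and
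$(t;u)_n=\prod_{j=0}^{n-1}(1-u^jt)$. For lattices, $[L:L']$ is the
additive index which equals $\dim_FL/L'$ when $L'\subseteq L$. Let
\[
 \cR=\Q[u^{\pm1},t^{\pm1}]
 \bigl[(1-u^it^j)^{-1}:\ (i,j)\in\Z^2\smallsetminus\{0\}\bigr].
\]
Each of the substitutions $u\mapsto q$ and $u\mapsto qt$ defines a
homomorphism $\cR\to\Bbbk$. \emph{A formula for $\cF$ or $\zeta$
without a superscript is asserted in both cases, with $u=q$ for $\rQ$
and $u=qt$ for $\rH$.}

The symmetric functions of degree $m$ over a ring $S$ form the module
$\Sym^m_S$. In a plethystic bracket, $X_i,z,q,t,u$ are letters. The
power sum $p_j$ raises every letter to the power $j$, and the
coefficients of the symmetric function are left unchanged.

\section{Flag functions and Macdonald polynomials}\label{sec:sym}

This section collects the symmetric-function identities. Its main
objects are the evaluations $\ev_\lambda$. They separate symmetric
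functions (Lemma~\ref{lem:ev}), and the vertex operators act on them
by adding a box (Lemma~\ref{lem:box}).

\subsection{Flag functions}
The function $\sH_N$ is symmetric because the Hall algebra is
commutative. From the definition,
\begin{equation}\label{eq:coprod}
 \sH_N[X+Y]=\sum_{U\subseteq N}\sH_U[X]\,\sH_{N/U}[Y],\qquad
 \sH_N[z]=z^{\dim N},
\end{equation}
where $U$ runs over submodules. If $y$ is nilpotent on $N$ of Jordan
type $\nu$, then $\sH_N$ is the modified Hall--Littlewood function
$q^{n(\nu)}Q'_\nu(X;q^{-1})$ \cite[Ch.~III, \S3]{Mac}. Jing's formula
for adding a largest part \cite{Ji}, \cite[Ch.~III, \S5, Ex.~8]{Mac}
reads
\begin{equation}\label{eq:jing}
 \sH_{F[y]/(y^k)\oplus N}
 =[z^k]\ \Omega[zX]\ \sH_N\bigl[qX+(1-q)/z\bigr]
 \qquad\text{if }y^kN=0.
\end{equation}

An \emph{overlattice} of $A_C$ is a finitely generated submodule of
its total ring of fractions which contains $A_C$.

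\begin{lemma}\label{lem:dual}
We have $\cF^\rH_{C,\ell}=\sum_Lt^{[L:A_C]}\,\sH_{L/xL}$, where $L$
runs over the overlattices of $A_C$.
\end{lemma}
\begin{proof}
By Weierstrass preparation, $A_C$ is the quotient of $\fo[y]$ by a
monic polynomial, so $\Hom_\fo(A_C,\fo)\cong A_C$ as a module. Hence
$I\mapsto L=\Hom_\fo(I,\fo)$ is a bijection from ideals of colength
$l$ to overlattices of index $l$. The modules $I/xI$ and $L/xL$ are
dual, so they have the same Jordan type.
\end{proof}

\subsection{Evaluations}
Put $q_1=u^{-1}$, $q_2=t$ and $\sM=(1-q_1)(1-q_2)$. We identify the
box of a partition in column $i\ge0$ and row $j\ge0$ with its weight
$\chi=q_1^iq_2^j$. Let $B_\lambda$ and $T_\lambda$ be the sum and the
product of the weights of $\lambda$. Let
$\tH_\lambda=\tH_\lambda[X;q_1,q_2]$ be the modified Macdonald
polynomial, so that $\nabla\tH_\lambda=T_\lambda\tH_\lambda$. We put
\[
 \hH_\lambda=T_\lambda^{-1}\omega\tH_\lambda,\qquad
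 \ev_\lambda(G)=G[1-\sM B_\lambda].
\]
Thus $\sN\hH_\lambda=u^{\binom{|\lambda|}2}T_\lambda\hH_\lambda$ and
$\zeta_C=\ev_\emptyset(\cF_{C,\ell})$.

Let $\langle\,,\rangle_*$ be the form for which the power sums are
orthogonal and
$\langle p_\rho,p_\rho\rangle_*=(-1)^{|\rho|}z_\rho\,p_\rho[-\sM]$.
The $\tH_\lambda$ have coefficients in $\cR$ and are orthogonal for
this form. Up to sign, their norms are products of nonzero binomials
$q_1^i-q_2^j$, which are units of $\cR$. Hence they form a basis over
$\cR$, and the form is perfect. By \cite[Thm.~I.1]{GHT}, every
symmetric function $g$ satisfies
\begin{equation}\label{eq:GHT}
 \bigl(\nabla^{-1}(g[X-\epsilon])\bigr)[\sM B_\mu-1]
 =\bigl\langle g,\tH_\mu[X+1]\bigr\rangle_*,
\end{equation}
where $\epsilon$ is a letter which is set equal to $-1$ after the
substitution.

\begin{lemma}\label{lem:ev}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\ev_\mu(\hH_\lambda)=\ev_\lambda(\hH_\mu)$ for all
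$\lambda,\mu$.
\item The forms $\ev_\mu$ with $|\mu|\le m$ generate
$\Hom_\cR(\Sym^m_\cR,\cR)$.
\item Let $m\ge1$ and $G\in\Sym^m_\Bbbk$. If $\ev_\mu(G)=0$ for all
$|\mu|<m$, then $G=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\langle\,,\rangle$ equal $(-1)^d\langle\,,\rangle_*$ in degree
$d$, and let $G\mapsto G^\flat$ be the linear map with
$\hH_\lambda^\flat=\tH_\lambda$. Take $g=\tH_\lambda[X+\epsilon]$ in
\eqref{eq:GHT} and multiply by $(-1)^{|\lambda|}$. By linearity we get
\[
 \ev_\mu(G)=\bigl\langle G^\flat[X+1],\tH_\mu[X+1]\bigr\rangle .
\]
This gives (i). For each $d$, the functions $\tH_\mu[X+1]$ with
$|\mu|\le d$ form a basis of the symmetric functions of degree at most
$d$. The top component of $G^\flat[X+1]$ is $G^\flat$, so (ii)
follows. In (iii), all lower components of $G^\flat[X+1]$ vanish.
Hence $G^\flat[X+z]=G^\flat[X]$, which means that $G^\flat$ does not
involve any of its variables. As $m\ge1$, it is zero.
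\end{proof}

For $k\ge0$ define the vertex operator
$\sD_kG=[z^k]\,\Omega[zX]\,G[X-\sM/z]$.

\begin{lemma}\label{lem:box}
There are units $c_{\lambda,\chi}\in\cR^\times$, indexed by the boxes
$\chi$ which can be added to $\lambda$, such that for all $k\ge0$
\[
 \ev_\lambda\circ\,\sD_k
 =\sum_\chi c_{\lambda,\chi}\,\chi^k\,\ev_{\lambda+\chi}.
\]
For $\lambda=(j)$ and $\chi=q_1^j$ the unit is $(1-t)/(1-u^jt)$.
\end{lemma}
\begin{proof}
Let $\chi'$ run over the removable boxes. There is one fewer of these
than of the addable boxes. Summing row by row gives
$1-\sM B_\lambda=\sum\chi-q_1q_2\sum\chi'$. Define the coefficients by
the partial fraction expansion
\[
 \Omega\bigl[z(1-\sM B_\lambda)\bigr]
 =\frac{\prod_{\chi'}(1-q_1q_2\chi'z)}{\prod_\chi(1-\chi z)}
 =\sum_\chi\frac{c_{\lambda,\chi}}{1-\chi z}.
\]
The monomials $\chi$ and $q_1q_2\chi'$ are pairwise distinct, so the
coefficients are units. For a polynomial $\phi$, the coefficient of
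$z^k$ in $\phi(z^{-1})/(1-\chi z)$ is $\chi^k\phi(\chi)$. Apply this
to $\phi(z^{-1})=G[1-\sM B_\lambda-\sM/z]$. For $\lambda=(j)$ the
fraction is $(1-q_1^jq_2z)/((1-q_1^jz)(1-q_2z))$, which gives the last
assertion.
\end{proof}

\section{Adding smooth branches}\label{sec:add}

A lattice on $C+\ell$ is an extension of a lattice on $\ell$ by a
lattice on $C$. Counting these extensions gives the same vertex
operator for both series, with $u=q$ and $u=qt$ respectively
(Proposition~\ref{prop:add}). By iteration we recover flag series from
scalar series (Corollary~\ref{cor:recover}) and compute the flag series
of certain unions of smooth branches (Proposition~\ref{prop:comb}).

\subsection{One branch}
By homogeneity, the following statement is
Theorem~\ref{thm:introC}(i).

\begin{proposition}\label{prop:add}
Let $\ell$ be an axis for $C$, let $m=C\cdot\ell$, and let $\ell'$ be
a smooth germ with $m<k=\ell\cdot\ell'<\infty$. Then
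$(C+\ell)\cdot\ell'=m+k$ and
\[
 \cF_{C+\ell,\ell'}=\frac{u^m}{1-t}\,\sD_k\cF_{C,\ell}.
\]
\end{proposition}
\begin{proof}
Write $\ell=\{x=0\}$ and $\ell'=\{x'=0\}$, so that
$R/(x,x')=F[y]/(y^k)$. The length of $R/(f,x,x')$ equals both
$\min(m,k)$ and $\min(C\cdot\ell',k)$. Hence $C\cdot\ell'=m$.

\emph{Step 1. Extensions.} Put $V=\tA_C[1/x]$ in case $\rQ$ and
$V=A_C[1/x]$ in case $\rH$. In the latter case we count overlattices,
by Lemma~\ref{lem:dual}. The modules $L$ to be counted are then
lattices in $V\oplus F((y))$, where $x$ acts by zero on $F((y))$.
Such a lattice is specified by $L'=L\cap V$, by its projection
$y^iF[[y]]$, and by the class $w\in x^{-1}L'/L'$ with $(w,y^i)\in L$.
All these triples occur. Put
\[
 N=L'/xL',\qquad \xi=xw\in N,\qquad U=F[y]\,\xi .
\]
Then $L/xL\cong F[[y]]\oplus N/U$. Since $\dim N=m<k$, we get
$L/(x,x')L\cong F[y]/(y^k)\oplus N/U$, with exactly one cyclic summand
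of length $k$. This is the quotient of $L/x'L$ by the $k$-th power of
the maximal ideal of $R/(x')$. As $L/x'L$ has length $m+k$, its type
is obtained from that of $N/U$ by adding the part $k+\dim U$. By
\eqref{eq:jing},
\begin{equation}\label{eq:ext}
 \sH_{L/x'L}=[z^k]\ \Omega[zX]\ z^{-\dim U}\sH_{N/U}[Y],\qquad
 Y=qX+(1-q)/z.
\end{equation}
Let $S$ be the sum of the terms $z^{-\dim U}\sH_{N/U}[Y]$ over all
$L$, each with its power of $t$. We must prove that
$(1-t)S=\cF_{C,\ell}[uX+(1-t)(1-u)/z]$.

\emph{Step 2. The Quot series.} The inclusion
$L\subseteq\tA_C\oplus F[[y]]$ means that $i\ge0$, $L'\subseteq\tA_C$
and $w\in\tA_C/L'$. The colength is $i+[\tA_C:L']$. The possible
submodules $U$ are thus the cyclic ones of the form $xL_1/xL'$, where
$xL_1\subseteq L'\subseteq L_1\subseteq\tA_C$. The number of elements
generating a module $U$ is $\sH_U[q-1]$, because the sum of these
numbers over all $U\subseteq N$ is $|N|$ for every $N$, by
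\eqref{eq:coprod}. Moreover $U\cong L_1/L'$ and $N/U=L'/xL_1$. Hence
\[
 (1-t)S=\sum_{L_1}t^{[\tA_C:L_1]}\sum_{xL_1\subseteq L'\subseteq L_1}
 \sH_{L'/xL_1}[Y]\ \sH_{L_1/L'}\bigl[t(q-1)/z\bigr].
\]
By \eqref{eq:coprod} this is $\cF^\rQ_{C,\ell}$ evaluated at
$Y+t(q-1)/z=qX+(1-t)(1-q)/z$.

\emph{Step 3. An identity with a marked vector.} For every finite
$F[[y]]$-module $N$ and every $v\in N$ we claim that
\begin{equation}\label{eq:marked}
 (1-t)\sum_{j\ge0}t^j\,\#\{\xi\in N:\ y^j\xi=v\}
 =\sum_{v\in U'\subseteq N}\sH_{U'}[1-t]\ (qt)^{\dim N/U'}.
\end{equation}
We compare Fourier transforms in $v$. For a linear form $\theta$ on
$N$, let $N_\theta$ be the largest submodule of $\ker\theta$. Its
codimension $d$ is the least $j$ with $\theta\circ y^j=0$. The
transform of the left side at $\theta$ is
$(1-t)|N|\sum_{j\ge d}t^j=|N|\,t^d$. The transform of the right side
is
\[
 |N|\sum_{U'\subseteq N_\theta}\sH_{U'}[1-t]\,t^{\dim N/U'}
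 =|N|\,t^d\,\sH_{N_\theta}[1]=|N|\,t^d .
\]
This proves \eqref{eq:marked}. It follows that for $v\in U$
\begin{equation}\label{eq:marked2}
 (1-t)\sum_{j\ge0}t^j\,\#\{\xi:\ F[y]\xi=U,\ y^j\xi=v\}
 =\sum_{v\in U'\subseteq U}\sH_{U'}[1-t]\ \sH_{U/U'}[qt-1].
\end{equation}
Indeed, summing either side over the submodules $U\subseteq N$ which
contain $v$ gives the corresponding side of \eqref{eq:marked}, and we
conclude by induction on the dimension.

\emph{Step 4. The Hilbert series.} The ring $A_{C+\ell}$ is generated
by $(1,1)\in V\oplus F((y))$. It meets $V$ in $A_Cv$, where
$v=x\cdot1$. The condition $(1,1)\in L$ means that $j=-i\ge0$ and
$1-y^jw\in L'$. The latter says that $v\in L'$ and that $y^j\xi$ is
the class $\bar v$ of $v$ in $N$. The index is
$[L:A_{C+\ell}]=j+[L':A_Cv]$. We apply \eqref{eq:marked2} and sum over
$U$ by \eqref{eq:coprod}:
\[
 (1-t)S=\sum_{L'\ni v}t^{[L':A_Cv]}\sum_{\bar v\in U'\subseteq N}
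 \sH_{U'}\bigl[(1-t)/z\bigr]\ \sH_{N/U'}\bigl[Y+(qt-1)/z\bigr].
\]
Let $L_1\ni v$ be the preimage of $U'$ in $L'$. For fixed $L_1$, the
lattices $L'$ correspond to the submodules $xL'/xL_1\cong N/U'$ of
$L_1/xL_1$, with quotient $U'$. Furthermore
$[L':A_Cv]=[L_1:A_Cv]+\dim N/U'$. By \eqref{eq:coprod} and
Lemma~\ref{lem:dual}, the sum is $\cF^\rH_{C,\ell}$ evaluated at
\[
 (1-t)/z+t\bigl(Y+(qt-1)/z\bigr)=qtX+(1-t)(1-qt)/z.\qedhere
\]
\end{proof}

\subsection{Combs}
For $r,m\ge0$, let $\cK_r(m)$ be the set of $\bk\in\Z^r$ with
$k_i>m+k_1+\dots+k_{i-1}$ for all $i$. For such a sequence put
\[
 \ell_i=\{x=y^{k_1}+\dots+y^{k_{i-1}}\}\quad(1\le i\le r+1),\qquad
 D_\bk=\ell_1+\dots+\ell_r .
\]
We call $D_\bk$ a \emph{comb} on $\ell_1=\{x=0\}$. Note that
$\ell_i\cdot\ell_j=k_i$ for $i<j$.

Let $\sT$ be a standard tableau whose boxes, in order of addition, are
$\chi_1,\dots,\chi_r$. Let $c_\sT$ be the product of the corresponding
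units of Lemma~\ref{lem:box}. For $\lambda\vdash r$ put
\[
 w_\sT(\bk)=\prod_{j=1}^r\bigl(u^{j-1}\chi_j\bigr)^{k_{r+1-j}},\qquad
 a_\lambda(\bk)=(1-t)^{-r}\sum_{\sT\text{ of shape }\lambda}
 c_\sT\,w_\sT(\bk).
\]

\begin{lemma}\label{lem:test}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\ell=\{x=0\}$, $C\cdot\ell=m$ and $\bk\in\cK_r(m)$, then
\[
 \zeta_{C+D_\bk}
 =u^{rm}\sum_{\lambda\vdash r}a_\lambda(\bk)\,
   \ev_\lambda(\cF_{C,\ell}).
\]
\item For every $m$, the vectors $(a_\lambda(\bk))_{\lambda\vdash r}$
with $\bk\in\cK_r(m)$ generate the free $\cR$-module on the partitions
of $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Add $\ell_1,\dots,\ell_r$ in turn by Proposition~\ref{prop:add}.
At step $i$ the axis changes from $\ell_i$ to $\ell_{i+1}$, and the
current intersection number is $m+k_1+\dots+k_{i-1}<k_i$. Thus
\[
 \cF_{C+D_\bk,\ell_{r+1}}
 =(1-t)^{-r}\,u^{rm+\sum_i(r-i)k_i}\
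  \sD_{k_r}\cdots\sD_{k_1}\cF_{C,\ell}.
\]
Now apply $\ev_\emptyset$ and use Lemma~\ref{lem:box} $r$ times.

(ii) The set $\cK_r(m)$ is closed under addition. It generates $\Z^r$,
since it contains $\bk$ and all $\bk+e_i$ for $\bk\in\cK_r(m+1)$. The
$w_\sT$ are distinct characters of $\Z^r$ with monomial values. Fix
$\sT$. For each $\sT'\ne\sT$ choose $\mathbf h\in\cK_r(m)$ with
$w_\sT(\mathbf h)\ne w_{\sT'}(\mathbf h)$. The difference operator
$\phi(\bk)\mapsto\phi(\bk+\mathbf h)-w_{\sT'}(\mathbf h)\phi(\bk)$
kills $w_{\sT'}$ and multiplies $w_\sT$ by a unit. The product of
these operators turns $(a_\lambda(\bk))_\lambda$ into a unit multiple
of the basis vector indexed by the shape of $\sT$.
\end{proof}

Lemmas~\ref{lem:test} and~\ref{lem:ev}(ii) together give the
following.

\begin{corollary}\label{cor:recover}
For every $m$ there are finitely many sequences
$\bk\in\bigcup_{r\le m}\cK_r(m)$ and elements $G_\bk\in\Sym^m_\cR$ such
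that
\[
 \cF_{C,\ell}=\sum_\bk\zeta_{C+D_\bk}\,G_\bk
\]
for every pair $(C,\ell)$ with $C\cdot\ell=m$, over every finite
field.
\end{corollary}

\begin{proposition}\label{prop:comb}
Let $\ell=\{x=0\}$ and $\ell^\perp=\{y=0\}$. For $\bk\in\cK_r(r)$ we
have
\[
 \cF_{D_\bk,\ell^\perp}
 =\sum_{\lambda\vdash r}a_\lambda(\bk)\,\hH_\lambda .
\]
Moreover, $\cF_{r\ell,\ell^\perp}=\hH_{(r)}/(t;u)_r$.
\end{proposition}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $s<r$ and
$\bk'\in\cK_s(r)$. Let $D'$ be the comb on $\ell^\perp$ obtained from
$D_{\bk'}$ by exchanging $x$ and $y$. We compute
$u^{-rs}\zeta_{D_\bk+D'}$ by Lemma~\ref{lem:test}(i), first adding
$D'$ to $D_\bk$ and then adding $D_\bk$ to $D'$. With the induction
hypothesis for $D'$, this gives
\[
 \sum_{\mu\vdash s}a_\mu(\bk')\,\ev_\mu(\cF_{D_\bk,\ell^\perp})
 =\sum_{\lambda\vdash r}\sum_{\mu\vdash s}
  a_\lambda(\bk)\,a_\mu(\bk')\,\ev_\lambda(\hH_\mu).
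\]
By Lemmas~\ref{lem:ev}(i) and~\ref{lem:test}(ii), the two sides of the
first formula have the same image under $\ev_\mu$ for all $|\mu|<r$.
They are equal by Lemma~\ref{lem:ev}(iii).

The coefficient of $t^l$ in a flag series with axis $\ell^\perp$
depends only on the ambient module modulo $y^{l+1}$. For $k_1>l$ these
quotients are the same for $D_\bk$ and $r\ell$. So
$\cF_{r\ell,\ell^\perp}$ is the $t$-adic limit of
$\cF_{D_\bk,\ell^\perp}$ as $k_1\to\infty$. Each $u^{j-1}\chi_j$ is a
monomial in $u,t$ with nonnegative exponents. Hence $w_\sT(\bk)$ is
divisible by $t^{k_1}$ unless $\sT$ has one row. For that tableau
$w_\sT=1$, and $c_\sT=(1-t)^r/(t;u)_r$ by Lemma~\ref{lem:box}.
\end{proof}

\section{Nilpotent matrices with a vector}\label{sec:nil}

Over the residue field, invariant functions of a nilpotent matrix and
one vector are spanned by counts of flags. We prove this for cyclically
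graded spaces (Lemma~\ref{lem:span}) and then record its Fourier
transform (Corollary~\ref{cor:fourier}).

Let $\bar V$ be an $F$-vector space graded by $\R/\Z$, with a
homogeneous basis $b_1,\dots,b_m$, and fix $s\in\R/\Z$. Let $\bar W$
be the space of pairs $(\gamma,v)$, where $\gamma$ is an endomorphism
of degree $s$ and $v$ is a vector of degree $0$. The group $\bar G$ of
graded automorphisms acts on $\bar W$. We write $\Av$ for the average
of a complex-valued function over $\bar G$. For $\eta\in\Z^m$, let
$\bar V^k$ be the span of the $b_i$ with $\eta_i\ge k$, and put
\begin{align*}
 \bar W^{>}(\eta)&=\{(\gamma,v)\in\bar W:\ v\in\bar V^0,\
   \gamma\bar V^k\subseteq\bar V^{k+1}\text{ for all }k\},\\
 \bar W^{\ge}(\eta)&=\{(\gamma,v)\in\bar W:\ v\in\bar V^0,\
   \gamma\bar V^k\subseteq\bar V^{k}\text{ for all }k\}.
\end{align*}

\begin{lemma}\label{lem:span}
Every $\bar G$-invariant function on $\bar W$ which is supported on
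the pairs with nilpotent $\gamma$ is a linear combination of the
functions $\Av\one_{\bar W^>(\eta)}$.
\end{lemma}
\begin{proof}
Fix $(\gamma,v)\in\bar W$ with $\gamma$ nilpotent.

\emph{Step 1. A canonical flag.} Let $\mathcal E$ be the algebra of
all endomorphisms of $\bar V$ which commute with $\gamma$. Following
\cite{AH}, put $U=\mathcal Ev$. For $k\ge0$, let $U^k=\gamma^kU$ and
let $U^{-k}$ be the preimage of $U$ under $\gamma^k$. These subspaces
are stable under $\mathcal E$. They are graded, because $\gamma$ and
$v$ are homogeneous. After conjugating the pair by $\bar G$, we may
assume that $U^k=\bar V^k$ for some $\eta$ and all $k$. Then
$(\gamma,v)\in\bar W^>(\eta)$.

\emph{Step 2. The tangent map.} Ignoring the grading, decompose
$\bar V$ into Jordan blocks $J_i$. Since $U$ is stable under
$\mathcal E$, it is the sum of the $U\cap J_i$. Let $\mu_i$ and
$\nu_i$ be the dimension and codimension of $U\cap J_i$ in $J_i$. If
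$\dim J_i\ge\dim J_j$, then $\mathcal E$ contains an injection
$J_j\to J_i$ and a surjection $J_i\to J_j$. These force
$\mu_i\ge\mu_j$ and $\nu_i\ge\nu_j$. The block $J_i$ contributes one
dimension to $U^k/U^{k+1}$ for each $k$ with $-\nu_i\le k<\mu_i$, and
these intervals are nested. Therefore
\[
 \sum_k\bigl(\dim U^k/U^{k+1}\bigr)^2
 =\sum_{i,j}\min(\dim J_i,\dim J_j)=\dim\mathcal E .
\]
Let $\fp\subseteq\End\bar V$ be the stabilizer of the flag, with
nilradical $\fn$. The left side above is $\dim\fp-\dim\fn$. The map
$\fp\to\fn$, $Y\mapsto[Y,\gamma]$, has kernel $\mathcal E$, so it is
surjective. Since $\mathcal Ev=U$, the map
\[
 \fp\to\fn\oplus U,\qquad Y\mapsto([Y,\gamma],Yv),
\]
is surjective too. Taking homogeneous components, we see that the
degree zero part of $\fp$ maps onto $\bar W^>(\eta)$.

\emph{Step 3. Triangularity.} Over $\overline F$, Step~2 shows that
the orbit of $(\gamma,v)$ under the stabilizer of the flag in $\bar G$
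is dense in $\bar W^>(\eta)$. Hence every other geometric
$\bar G$-orbit which meets $\bar W^>(\eta)$ has smaller dimension than
that of $(\gamma,v)$. The stabilizer of $(\gamma,v)$ is open in an
affine space, so it is connected. By Lang's theorem, the $F$-points of
its geometric orbit form a single orbit. Thus
$\Av\one_{\bar W^>(\eta)}$ is a positive multiple of the
characteristic function of this orbit, plus a function supported on
orbits of smaller dimension. We conclude by induction on the
dimension.
\end{proof}

\begin{corollary}\label{cor:fourier}
Let $s=0$. Let $\fh$ be a subspace of the degree zero endomorphisms
whose orthogonal complement for the trace form consists of nilpotent
elements. If a function $\varphi$ on $\bar W$ is invariant under
translation of $\gamma$ by $\fh$, then $\Av\varphi$ is a linear
combination of the functions $\Av\one_{\bar W^\ge(\eta)}$.
\end{corollary}
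\begin{proof}
The Fourier transform in $\gamma$ commutes with $\Av$. It sends
$\varphi$ to a function supported where $\gamma\in\fh^\perp$, and it
sends $\one_{\bar W^\ge(\eta)}$ to a nonzero multiple of
$\one_{\bar W^>(\eta)}$. Apply Lemma~\ref{lem:span}.
\end{proof}

\section{The blow-up formula}\label{sec:blowup}

We first show that a blow-up acts on each flag series by some linear
operator which does not depend on the curve
(Propositions~\ref{prop:hilb} and~\ref{prop:quot}). The combs of
Section~\ref{sec:add} then determine both operators. Throughout this
section $F$ and $m$ are fixed. We write $\sH_{N,\gamma}$ for the flag
function of a vector space $N$ with an endomorphism $\gamma$.

\subsection{Lattices containing a cyclic vector}
For a monic $P\in\fo[z]$ of degree $m$, identify $\fo[z]/(P)$ with
$\fo^m$ by the basis $1,z,\dots,z^{m-1}$. Let $\gamma_P$ be
multiplication by $z$, and let $v_P=1$. For $\gamma=\gamma_P$ or
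$\gamma=x\gamma_P$ put
\[
 \Phi(\gamma)=\sum_Lt^{[L:\fo^m]}\,\sH_{L/xL,\gamma}\in\Sym^m_\Bbbk,
\]
where $L\subset K^m$ runs over the lattices with $\gamma L\subseteq L$
and $v_P\in L$.

\begin{proposition}\label{prop:hilb}
There is a $\Bbbk$-linear operator $\sN'$ on $\Sym^m_\Bbbk$ such that
$\Phi(x\gamma_P)=\sN'\,\Phi(\gamma_P)$ for all $P$.
\end{proposition}
\begin{proof}
\emph{Step 1. Orbital integrals.} Let $W=\End(K^m)\oplus K^m$, and fix
a Haar measure on $G=\GL_m(K)$. For $\varphi\in C_c^\infty(W)$, let
$J(\varphi)$ be the function
\[
 P\longmapsto\sum_{d\in\Z}t^d\int_{\val\det g=d}
 \varphi(g\gamma_Pg^{-1},gv_P)\,dg .
\]
The columns of $g$ are the vectors $(g\gamma_Pg^{-1})^igv_P$, so $g$
is bounded on the support of the integrand. Hence each integral is
over a compact set, and it vanishes for $d\ll0$. Thus $J(\varphi)$ has
values in $\Bbbk$. It is unchanged when $\varphi$ is translated by an
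element of $G$ with unit determinant.

For $a\in\R^m$ and $s\in\R$, give the monomial $x^kE_{ij}$ the weight
$k+a_i-a_j-s$, and give $x^ke_i$ the weight $k+a_i$. Let $W_{a,s}$ and
$W^+_{a,s}$ be the lattices in $W$ spanned by the monomials of
nonnegative and of positive weight. Let $V_r\subset K^m$ be the
lattice spanned by the $x^ke_i$ of weight at least $r$. Then
$V_{r+1}=xV_r$, and
\[
 W_{a,s}=\{(\gamma,v):\ v\in V_0,\ \gamma V_r\subseteq V_{r+s}
 \text{ for all }r\in\R\}.
\]
Let $\alpha$ list the dimensions of the successive quotients of the
chain $(V_r)_{0\le r\le1}$. Every composition of $m$ arises in this
way. The chains $g^{-1}V_\bullet$ are all the lattice chains with
these dimensions, and $\val\det g=[g^{-1}V_0:V_0]$. Therefore
\[
 J(\one_{W_{a,0}})=c\,[X^\alpha]\,\Phi(\gamma_P),\qquad
 J(\one_{W_{a,-1}})=c\,[X^\alpha]\,\Phi(x\gamma_P),
\]
where $c$ is $t^{[\fo^m:V_0]}$ times the volume of the stabilizer of
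the chain. Let $\mathcal D$ be the $\Bbbk$-span of the functions
$J(\one_{W_{a,0}})$. It suffices to prove that
$J(\one_\cW)\in\mathcal D$ for every lattice $\cW=W_{a,s}$ with
$-1\le s\le0$.

\emph{Step 2. Heights.} The \emph{height} $\sigma$ of $\cW$ is the
supremum of the $s'\in[-1,0]$ such that $\cW=W_{a',s'}$ for some $a'$.
Translation of $a$ by $\Z^m$ preserves the height, and up to such
translations there are finitely many lattices $\cW$. Hence there are
finitely many heights, and we argue by descending induction.

The set of $(a',s')$ defining $\cW$ is bounded, because $V_0$
determines the integer parts of the $a'_i$. Choose a point
$(a,\sigma)$ in its closure. By continuity of the weights,
\[
 W^+_{a,\sigma}\subseteq\cW\subseteq W_{a,\sigma}.
\]
The quotient $W_{a,\sigma}/W^+_{a,\sigma}$ has as a basis the
monomials of weight zero. It is the space $\bar W$ of
Section~\ref{sec:nil}, with $\deg b_i=a_i$ and $s=\sigma$. We regard
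functions on $\bar W$ as functions on $W$ supported on $W_{a,\sigma}$;
in particular $\one_\cW$ is such a function. The group $\bar G$ embeds
in $G$ by $(g_{ij})\mapsto(g_{ij}x^{a_j-a_i})$. Its image has unit
determinants and preserves the weights, so $J(\varphi)=J(\Av\varphi)$
for functions on $\bar W$.

Let $\eta\in\Z^m$, and let $\varepsilon>0$ be small. Perturbing the
parameters by multiples of $\varepsilon$ affects the signs of the
weights only for the monomials of weight zero. Hence
\begin{equation}\label{eq:perturb}
 \one_{\bar W^>(\eta)}
   =\one_{W_{a+\varepsilon\eta,\,\sigma+\varepsilon}},\qquad
 \one_{\bar W^\ge(\eta)}=\one_{W_{a+\varepsilon\eta,\,\sigma}}.
\end{equation}

\emph{Step 3. Height zero.} Let $\sigma=0$. Write $\cW=W_{a',s'}$ with
$s'\le0$, and put $\delta=a'-a$. The image of $\cW$ in $\bar W$ is the
direct sum of a space of vectors and a space $\fh$ of matrices. The
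latter is spanned by the degree zero matrix units $E_{ij}$ with
$\delta_i-\delta_j\ge s'$. So $\fh^\perp$ is spanned by matrix units
$E_{ji}$ with $\delta_j>\delta_i$, and its elements are nilpotent.
Corollary~\ref{cor:fourier} and the second identity in
\eqref{eq:perturb} give $J(\one_\cW)\in\mathcal D$.

\emph{Step 4. Negative height.} Let $\sigma<0$, and let
$(\gamma,v)\in W_{a,\sigma}$ be conjugate to some $(\gamma_P,v_P)$.
The powers of $\gamma$ are bounded, because those of $\gamma_P$ are.
For large $k$ we therefore have $(\gamma^k,0)\in W^+_{a,k\sigma}$,
which says that the image of $\gamma$ in $\End\bar V$ is nilpotent.
Hence $J(\one_\cW)$ is unchanged if we replace $\one_\cW$ by zero
outside the nilpotent pairs of $\bar W$. By Lemma~\ref{lem:span} and
the first identity in \eqref{eq:perturb}, it is a linear combination
of functions $J(\one_{\cW'})$, where $\cW'$ has height greater than
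$\sigma$. These lie in $\mathcal D$ by induction.
\end{proof}

\subsection{Lattices with a given saturation}
Let $\Lambda$ be a free $\fo$-module of rank $m$. For
$\gamma\in\End_\fo\Lambda$ put
\[
 S(\gamma)=\sum_Lt^{[\Lambda:L]}\,\sH_{L/xL,\,x\gamma},
\]
where $L\subseteq\Lambda$ runs over the lattices with
$x\gamma L\subseteq L$ and $\fo[\gamma]L=\Lambda$.

\begin{proposition}[cf.\ \cite{Ob2}]\label{prop:quot}
There is a $\Bbbk$-linear operator $\sN''$ on $\Sym^m_\Bbbk$ such that
$S(\gamma)=\sN''\,\sH_{\Lambda/x\Lambda,\gamma}$ for all $\gamma$.
\end{proposition}
\begin{proof}
Put $\bar V=\Lambda/x\Lambda$, and denote images in $\bar V$ or
$\End\bar V$ by a bar. A pair $(\beta,B)$, consisting of an
endomorphism and a subspace of $\bar V$, is \emph{generating} if
$F[\beta]B=\bar V$. For such a pair,
\begin{equation}\label{eq:control}
 [\beta,\End\bar V]+\Hom(\bar V,B)=\End\bar V .
\end{equation}
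Indeed, an endomorphism orthogonal to the left side for the trace form
commutes with $\beta$ and vanishes on $B$, so it is zero.

Fix $l$ and $\alpha$. Consider the finitely many lattice chains
$L=L^0\supseteq\dots\supseteq L^r=xL$ in $\Lambda$ with
$[\Lambda:L]=l$ and successive quotients of dimensions $\alpha$. Put
\[
 \fh(L^\bullet)=\{\gamma\in\End\Lambda:\ x\gamma L^j\subseteq L^j
 \text{ for all }j\}.
\]
This is an open submodule containing $\Hom(\Lambda,L)$. By Nakayama's
lemma, the coefficient $S_{l,\alpha}(\gamma)$ of $t^lX^\alpha$ counts
the chains for which $\gamma\in\fh(L^\bullet)$ and
$(\bar\gamma,\bar L)$ is generating.

\emph{Step 1. Reduction modulo $x$.} Fix a chain with
$(\bar\gamma,\bar L)$ generating. Put $\fg_k=x^k\End\Lambda$ and
$\fb=x\Hom(\Lambda,L)$. Let $g\in1+\fg_1$ be random for the Haar
measure. For $k\ge1$, replacing $g$ by $g(1+x^kY)$ changes
$g^{-1}\gamma g$ by $x^k[\gamma,Y]$ modulo $\fg_{k+1}$. By
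\eqref{eq:control}, this change is equidistributed in
$(\fg_k+\fb)/(\fg_{k+1}+\fb)$ as $Y$ varies. By induction,
$g^{-1}\gamma g$ is equidistributed in $\gamma+\fg_1$ modulo
$\fg_k+\fb$, for every $k$. For large $k$ we have
$\fg_k+\fb\subseteq\fh(L^\bullet)$. So $g^{-1}\gamma g$ lies in
$\fh(L^\bullet)$ with the same probability as a random lift of
$\bar\gamma$.

Since $S$ is invariant under conjugation, it follows that
$S_{l,\alpha}(\gamma)=\sum_Bn(\bar\gamma,B)$. Here $n(\beta,B)=0$ if
the pair is not generating, and otherwise
\[
 n(\beta,B)=\sum_{L^\bullet:\ \bar L=B}
 \operatorname{Prob}\bigl(\text{a random lift of $\beta$ lies in }
 \fh(L^\bullet)\bigr).
\]
The function $n$ is invariant under $\GL(\bar V)$. It is also
invariant under translation of $\beta$ by $\Hom(\bar V,B)$, because
$\Hom(\Lambda,L)\subseteq\fh(L^\bullet)$.

\emph{Step 2. Krylov flags.} This step is a form of the feedback
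reduction of \cite{Br}. The \emph{Krylov flag} of a generating pair is
$B_i=B+\beta B+\dots+\beta^iB$. For a flag $B_\bullet$, let
$n_{B_\bullet}(\beta)$ be $n(\beta,B_0)$ if $B_\bullet$ is the Krylov
flag of $(\beta,B_0)$, and zero otherwise. We claim that
$n_{B_\bullet}$ is invariant under translation by the parabolic
subalgebra $\fp$ of the flag.

Grade $\bar V$ by the nonnegative integers so that $B_i$ is the sum of
the degrees at most $i$. Then $\beta$ has Krylov flag $B_\bullet$ if
and only if $\beta=\beta_1+\beta_0+\beta_{-1}+\cdots$, with $\beta_j$
of degree $j$ and $(\beta_1,B_0)$ generating. Let $\beta_{-k}$ be the
first nonzero term after $\beta_1$. By \eqref{eq:control} there is $Y$
of degree $-k-1$ with $\beta_{-k}+[\beta_1,Y]\in\Hom(\bar V,B_0)$.
Replace $\beta$ by $(1+Y)^{-1}\beta(1+Y)$ and subtract this element.
This removes $\beta_{-k}$, keeps the terms of higher degree, and
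preserves $n(\beta,B_0)$. Repeating the step gives
$n(\beta,B_0)=n(\beta_1,B_0)$, which proves the claim.

\emph{Step 3. Conclusion.} The function
$S_{l,\alpha}=\sum_{B_\bullet}n_{B_\bullet}$ of $\bar\gamma$ equals
its average over $\GL(\bar V)$. Place $\bar V$ in a single nonzero
degree of $\R/\Z$, so that the vector of Section~\ref{sec:nil} is
absent. Apply Corollary~\ref{cor:fourier} to each $n_{B_\bullet}$,
with $\fh=\fp$. It expresses $S_{l,\alpha}$ as a linear combination of
numbers of $\bar\gamma$-stable flags, and these are the coefficients
of $\sH_{\bar V,\bar\gamma}$.
\end{proof}

\subsection{Identification of the operator}

\begin{theorem}\label{thm:blowup}
If $\ell$ is a transverse axis for $C$, then, in the notation of
Theorem~\ref{thm:introC}\textup{(ii)},
\[
 \cF_{C,\ell}=\sN\,\Pi,\qquad
 \Pi=\prod_{p\in E}\psi_{\deg p}\bigl(\cF_{C_p,E}\bigr).
\]
\end{theorem}
\begin{proof}
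Let $\ell=\{x=0\}$, and take for $f$ a Weierstrass polynomial in $y$
of degree $m=\mult(C)$. Then $P(z)=x^{-m}f(x,xz)$ is a monic element
of $\fo[z]$. It defines the strict transform, while $E$ is given by
$x=0$. Thus
\[
 \fo[z]/(P)=\prod_pA_{C_p},\qquad \tA_C=\bigoplus_p\tA_{C_p}.
\]
Modules over $\fo[z]/(P)$ and their flags split according to the
points $p$. Dimensions over $F$ are $\deg p$ times dimensions over the
residue field of $p$. Using Lemma~\ref{lem:dual} in the first case, we
get
\[
 \Pi^\rH=\Phi(\gamma_P),\qquad
 \Pi^\rQ=\sum_{\Lambda\subseteq\tA_C,\ z\Lambda\subseteq\Lambda}
 t^{[\tA_C:\Lambda]}\,\sH_{\Lambda/x\Lambda,z}.
\]
The ring $A_C$ has the basis $(xz)^i$, $0\le i<m$, so it has index
$\binom m2$ in $\fo[z]/(P)$. By Proposition~\ref{prop:hilb},
\[
 \cF^\rH_{C,\ell}=t^{\binom m2}\Phi(x\gamma_P)
 =t^{\binom m2}\sN'\,\Pi^\rH .
\]
Grouping the submodules $L\subseteq\tA_C$ by $\Lambda=\fo[z]L$, we get
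$\cF^\rQ_{C,\ell}=\sN''\Pi^\rQ$ from Proposition~\ref{prop:quot}.

In each case we have $\cF_{C,\ell}=\sN_0\Pi$ for a $\Bbbk$-linear
operator $\sN_0$ independent of $C$. To determine it, let
$\bk\in\cK_m(2m)$ and $\bk^+=\bk+(1,\dots,1)$. Both sequences lie in
$\cK_m(m)$. The strict transform of $D_{\bk^+}$ is $D_\bk$, with
exceptional curve $\{y=0\}$. Moreover
$a_\lambda(\bk^+)=u^{\binom m2}T_\lambda\,a_\lambda(\bk)$. Hence
Proposition~\ref{prop:comb} gives
\[
 \sN_0\sum_{\lambda\vdash m}a_\lambda(\bk)\,\hH_\lambda
 =\sum_{\lambda\vdash m}a_\lambda(\bk)\,
   u^{\binom m2}T_\lambda\,\hH_\lambda .
\]
By Lemma~\ref{lem:test}(ii), $\sN_0=\sN$.
\end{proof}

\section{Equisingular invariance and polynomiality}\label{sec:main}

Corollary~\ref{cor:recover}, Proposition~\ref{prop:comb} and
Theorem~\ref{thm:blowup} form one recursion over $\cR$ for both
series. We show that it terminates and depends only on the type. We
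then pass to small fields and to $\C$.

\subsection{Finite fields}

\begin{theorem}\label{thm:main}
For every type of pairs there is $\mathbf F\in\Sym_\cR$, whose
monomial coefficients have expansions in $\Z[u][[t]]$, such that
\[
 \cF^\rQ_{C,\ell}=\mathbf F(X;q,t),\qquad
 \cF^\rH_{C,\ell}=\mathbf F(X;qt,t)
\]
for every pair of this type over every finite field $\F_q$. The same
holds for types of germs, with $\zeta_C$ and an element
$\mathbf Z\in\cR$.
\end{theorem}
\begin{proof}
Call a type \emph{good} if there is $\mathbf F$ or $\mathbf Z$ over
$\cR$ for which the two identities hold for all its realizations with
$q$ sufficiently large. Note that $\psi_d$ preserves $\cR$. It carries
a series of this form over $\F_{q^d}$ to one of this form over $\F_q$,
in both cases $\rQ$ and $\rH$.

The type of $C$ determines the degrees of the points $p$ and the types
of the pairs $(C_p,E)$. Indeed, the strict transforms of geometric
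branches $B_1\ne B_2$ satisfy
\[
 B_1'\cdot E=\mult(B_1),\qquad
 B_1'\cdot B_2'=B_1\cdot B_2-\mult(B_1)\mult(B_2),
\]
and each multiplicity sequence loses its first entry. Two transforms
pass through the same geometric point exactly when their intersection
number is positive. The closed points $p$ are the Frobenius orbits of
these geometric points.

\emph{Step 1. Smooth branches.} Consider the pairs in which every
geometric branch has intersection number one with $\ell$. We use
induction on the sum of the intersection numbers of distinct geometric
branches. If there is at most one geometric branch, the type is good
by the second formula of Proposition~\ref{prop:comb}. Otherwise we
apply Theorem~\ref{thm:blowup}. Each $(C_p,E)$ is again a pair of this
kind, with a smaller sum.

\emph{Step 2. Arbitrary germs and pairs.} Let $\Delta(C)$ be the sum
of the $\delta$-invariants of the geometric branches. We prove by
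induction on $\Delta$ that all types of germs are good. If $q$ is at
least the number of geometric branches, then $C$ has a transverse axis
$\ell$, and the type of $(C,\ell)$ is determined by that of $C$. For
$\Delta(C)=0$ we use Step~1.

Let $\Delta(C)>0$. Theorem~\ref{thm:blowup} and
Corollary~\ref{cor:recover} express $\zeta_C$ as a polynomial in the
series $\psi_{\deg p}(\zeta_{C_p+D_\bk})$, where $D_\bk$ is a comb on
$E$. The coefficients lie in $\cR$ and depend only on the type of $C$.
Since $k_1>C_p\cdot E$, a branch of $C_p$ has the same intersection
number with each branch of the comb as with $E$. So the type of
$C_p+D_\bk$ is determined as well. The comb has smooth branches, and a
blow-up lowers the $\delta$-invariant of a singular branch. Hence
$\Delta(C_p+D_\bk)<\Delta(C)$, which completes the induction. By
Corollary~\ref{cor:recover}, all types of pairs are good too.

\emph{Step 3. Integrality and small fields.} We treat pairs; germs are
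treated in the same way. Fix a realization over any field $\F_q$, and
let $e$ be the order of its Frobenius permutation. For $r\equiv1$
modulo $e$, extension of constants to $\F_{q^r}$ preserves the type.
The coefficient of $t^lX^\alpha$ in the resulting series $\cF^\rQ$ is
$\#Y(\F_{q^r})$, for a fixed closed subscheme $Y$ of a flag variety of
$\tA_C/x^{l+1}\tA_C$. We take $Y$ empty for $l<0$.

Expand $\mathbf F$ as a Laurent series in $t$, and let $\rho(u)$ be
the coefficient of $t^lX^\alpha$. It is a rational function whose
poles lie at zero or at roots of unity. By Step~2,
$\rho(q^r)=\#Y(\F_{q^r})$ for all large $r\equiv1$. A rational
function over $\Q$ with integer values at infinitely many integers is
a polynomial, so $\rho=\sum_jc_ju^j$ with $c_j\in\Q$.

By the rationality of zeta functions \cite{Dw}, there are nonzero
complex numbers $\beta_i$ with $\#Y(\F_{q^r})=\sum_i\pm\beta_i^{\,r}$
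for all $r\ge1$. Write $r=1+en$. Both sides of
$\rho(q^r)=\#Y(\F_{q^r})$ are linear combinations of geometric
progressions in $n$ with nonzero ratios. Since they agree for large
$n$, their coefficients agree. Thus the equality holds for $r=1$.
Moreover, $c_j$ is the sum of the roots of unity $\pm\beta_i/q^j$ with
$\beta_i^e=q^{je}$, so $c_j\in\Z$. This proves the assertions on the
expansion and on $\cF^\rQ$.

The substitution $u\mapsto qt$ is a homomorphism on $\Q[u][[t]]$.
After clearing denominators we see that it may be applied to the
expansion of $\mathbf F$. Hence each coefficient of
$\mathbf F(X;qt,t)$ is a polynomial in $q$. Its value at $q^r$ counts
the points of the corresponding parabolic Hilbert scheme for large
$r\equiv1$. The argument with geometric progressions extends this to
$r=1$.
\end{proof}

\begin{corollary}\label{cor:num}
For a split type, $\mathbf P=\mathbf Z\prod_i(t;u)_{n_i}$ lies in
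$\Z[u,t]$, and $\mathbf P(q,t)=\sum_{L\in E_C}t^{\dim\tA_C/L}$.
\end{corollary}
\begin{proof}
Put $\mathbf O=\prod_iO_i$, and group the submodules $L\subseteq\tA_C$
by $\mathbf OL$. Every $\mathbf O$-submodule of finite colength is
isomorphic to $\tA_C$, and these submodules have the generating series
$\prod_i(t;q)_{n_i}^{-1}$ \cite{So}. This gives the formula for
$\mathbf P(q,t)$. Every $L\in E_C$ contains $\mathfrak c\tA_C$, where
$\mathfrak c$ is the conductor of the reduced germ. So the degree of
$\mathbf P(q^r,t)$ is bounded independently of $r$, and $\mathbf P$ is
a polynomial.
\end{proof}

\subsection{Complex germs}
We use the following theorem of Katz \cite{Ka}. Let $Y$ be a separated
scheme of finite type over a finitely generated subring $B\subset\C$.
Suppose that a polynomial $\rho$ satisfies $\#Y(\F_q)=\rho(q)$ for
every homomorphism $B\to\F_q$. Then the Hodge--Deligne polynomial of
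$Y_\C$ is $\rho(ab)$.

\begin{theorem}\label{thm:complex}
For a pair $(C,\ell)$ over $\C$, the Hodge--Deligne polynomials of the
parabolic Quot and Hilbert schemes have the generating series
$\mathbf F(X;ab,t)$ and $\mathbf F(X;abt,t)$.
\end{theorem}
\begin{proof}
Let $\ell=\{x=0\}$, and parametrize the branches by $x=s^{m_i}$,
$y=y_i(s)$. We may take for $f_i$ the characteristic polynomial of
$y_i$ on $\C[[s]]$ over $\C[[x]]$. The schemes of colength $l$ depend
only on $A_C$ and $\tA_C$ modulo $x^{l+1}$. Truncating the $y_i$ in
high degree changes neither these modules nor the type. So we may
assume that the $y_i$ are polynomials over a finitely generated ring
$B\subset\C$, and the schemes are then defined over $B$.

The type is computed by finitely many blow-ups, which involve the
vanishing or nonvanishing of finitely many coefficients. After
inverting the nonzero ones, every homomorphism $B\to\F_q$ gives a
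split pair of the same type. Now apply Theorem~\ref{thm:main} and the
theorem of Katz.
\end{proof}

\section{Examples}\label{sec:ex}

We apply the formulas to a family of branches, to ordinary multiple
points, and to nonreduced nodes.

\subsection{Cusps}
After $k$ blow-ups, the germ $y^m=x^{km+1}$ becomes the smooth germ
$z^m=x$. Its flag series for the axis $x=0$ is $h_m/(1-t)$. Hence
$\mathbf F=\sN^kh_m/(1-t)$, and for $k=1$ the numerator is
$\mathbf P=u^{\binom m2}C_m(u^{-1},t)$, where $C_m$ is the
$q,t$-Catalan number. For $y^3=x^4$ we find
\[
 \mathbf P=1+(u+u^2)t+u^2t^2+u^3t^3,\qquad
 \zeta^\rH=\frac{1+qt^2+q^2t^3+q^2t^4+q^3t^6}{1-t}.
\]
The first formula agrees with \cite[\S1.3]{Ob2}.

\subsection{Ordinary multiple points}
Let $C$ consist of distinct lines, permuted by Frobenius with cycle
type $\rho$. One blow-up gives
$\mathbf F=\sN p_\rho/\prod_i(1-t^{\rho_i})$. For two rational lines
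and for two conjugate lines, $\mathbf Z$ is respectively
\[
 \frac{1-t+ut}{(1-t)^2},\qquad \frac{1+t+ut}{1-t^2}.
\]
For three rational lines,
$\mathbf P=1+(u^2+u-2)t+(u-1)^2t^2+u(u-1)^2t^3$, and therefore
\[
 (1-t)^3\zeta^\rH=1-2t+(1+q)t^2+(q^2-2q)t^3+(q+q^2)t^4
 -2q^2t^5+q^3t^6 .
\]

\subsection{Nonreduced nodes}
Let $k_1\to\infty$ in Lemma~\ref{lem:test}(i), as in the proof of
Proposition~\ref{prop:comb}. For $m=C\cdot\ell$ this gives
\[
 \zeta_{C+r\ell}
 =\frac{u^{rm}}{(t;u)_r}\ \cF_{C,\ell}\bigl[t+u^{-r}(1-t)\bigr].
\]
Take $C=\{y^m=0\}$ and use $\hH_{(m)}=(u;u)_m\,h_m[X/(1-u)]$. For the
germ $x^ry^m=0$ we obtain
\[
 \mathbf P=\sum_{j=0}^m\genfrac{[}{]}{0pt}{}{m}{j}_u
 (u^rt)^j\,(t;u)_{m-j}.
\]
For earlier work on nodal germs, see \cite{Lu,HJO2}.

\end{document}
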